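\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\G{\Gamma}
\def\SL{\mathrm{SL}_2(\mathbb Z)}
\def\Sym{\mathrm{Sym}}
\def\an{\mathrm{an}}
\def\cO{\mathcal O}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\cV{\mathcal V}
\def\cE{\mathcal E}
\def\cN{\mathcal N}
\def\cL{\mathcal L}
\def\fM{\mathfrak M}

\begin{document}

\title[On the bad primes of a noncongruence subgroup]
{On Atkin--Swinnerton-Dyer congruences and $\ell$-adic representations at the bad primes of a noncongruence subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\G\subset\SL$ be a subgroup of finite index, and let $W_k$ be the $\ell$-adic representation which Scholl attached to its cuspforms of weight $k\ge3$. We study the primes $p$ that his theory leaves out, and show the following.
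\begin{itemize}
\item[1.] There are Atkin--Swinnerton-Dyer congruences at every prime. Once the Fourier coefficients of a cuspform are rescaled by a $p$-adic radius of convergence, they satisfy the recursion given by a Frobenius element on $W_k$, modulo $p^{-c}n^{k-1}$ for a constant $c$.
\item[2.] There is a criterion of N\'eron--Ogg--Shafarevich type. If $-1\in\G$ and $p$ does not divide the level, then the modular covering has potentially good reduction if and only if inertia has finite image on $W_k$ for a single even $k\ge4$.
\end{itemize}
For arbitrary $p$, we also decide in terms of local monodromy whether the powers of $p$ in the denominators are bounded. The proofs use the stable model of the modular curve marked by its cusps.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $\G\subset\SL$ be a subgroup of finite index and $S_k(\G)$ its space of cuspforms of weight $k$. If $\G$ is a congruence subgroup, the Fourier coefficients have bounded denominators. The coefficients of a newform $\sum a(n)q^n$ obey a recursion
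\[
a(np)-a(p)a(n)+\chi(p)p^{k-1}a(n/p)=0
\]
at \emph{every} prime $p$, where $\chi(p)=0$ if $p$ divides the level. Whether $p$ is good or bad, this recursion can be read off from the Galois representation of the newform at $p$ (\cite{Del}, \cite{Car}).

\subsection{}
For noncongruence subgroups, Atkin and Swinnerton-Dyer (ASD) found by computation that the recursion survives as a congruence \cite{ASD}. Let $d=\dim S_k(\G)$, and assume that the modular curve and its cusp $\infty$ are defined over $\Q$. Scholl \cite{Sch85} constructed a $2d$-dimensional $\ell$-adic representation $W_k$ and proved, for almost all $p$, that
\begin{equation}\label{eq:scholl}
a(np^d)+A_1a(np^{d-1})+\dots+A_{2d}\,a(n/p^d)\equiv0 \mod (np)^{k-1}.
\end{equation}
Here the $a(n)$ are the coefficients of any $p$-integral cuspform, and the $A_i$ are those of the characteristic polynomial of Frobenius on $W_k$. His theorem was extended to weakly holomorphic forms in \cite{KS} and to meromorphic forms in \cite{ALS}. See \cite{LL} for a survey.

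All of these results discard the primes that divide a cusp width and the primes where the map to the $j$-line has bad reduction. Yet it is at those primes that noncongruence forms differ most from congruence forms. By the theorem of Calegari, Dimitrov and Tang \cite{CDT}, the denominators are unbounded at one of them at least; see \cite{Guo} for the rate of growth and \cite{HY} for a recent example. On the Galois side, the closest earlier work is again due to Scholl. In \cite{Sch96} he used vanishing cycles to give a sufficient geometric condition for inertia to act with a long Jordan block, and in \cite{Sch06} he applied it to groups of index $7$.

Two questions remain. Is there a form of \eqref{eq:scholl} at the bad primes? And can one tell from $W_k$ which primes are bad? We answer both.

\subsection{}
Let $p$ be any prime and $k\ge3$. Let $R\le1$ be the $p$-adic radius of convergence of the expansions at $\infty$ of the modular forms for $\G$. Let $\sigma$ be a geometric Frobenius element of a $p$-adic field of definition with residue field $\F_Q$, and write $\det(1-T\sigma\mid W_k)=\sum A_iT^i$. Note that the determinant is taken on the whole of $W_k$, and not on the inertia invariants. For a suitable $\rho$ with $|\rho|=R$, we prove that the rescaled coefficients $b(n)=a(n)\rho^n$ of every cuspform satisfy
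\[
b(n)+A_1b(n/Q)+\dots+A_{2d}\,b(n/Q^{2d})\equiv0\mod p^{-c}n^{k-1},\qquad n\ge1,
\]
with $c$ independent of $n$. There is no hypothesis on the reduction, on the cusp widths, or on the size of $p$. The precise statement is Theorem \ref{thm:asd}, and the 3-term case is Corollary \ref{cor:three}. We do not determine $c$, so at a good prime we recover \eqref{eq:scholl} only up to a bounded power of $p$.

\subsection{}
Suppose now that $-1\in\G$ and that $p$ divides no cusp width. Theorem \ref{thm:nos} says that the covering defined by $\G$ has potentially good reduction at $p$ exactly when inertia has finite image on $W_k$ for one even $k\ge4$. If the reduction is bad, then inertia has a Jordan block of size at least $k-2$ in every even weight $k\ge4$. Thus the phenomenon of \cite{Sch96} occurs at every bad prime of this kind. Theorem \ref{thm:den} treats all primes: after intersecting $\G$ with a principal congruence subgroup, the denominators are bounded at $p$ exactly when the monodromy operator on $W_6$ has square zero.

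\subsection{}
Our construction of a Frobenius operator from the components of a semistable model follows Coleman and Iovita \cite{CI}. The passage from cohomology to congruences is that of Katz \cite{Ka81} and Scholl \cite{Sch85}. The main point is that at a prime of unbounded denominators the cusp may lie on a component over which the universal elliptic curve is everywhere degenerate. On such a component we use the Tate curve to write down a Frobenius structure, with a branch of the logarithm adapted to $\rho$.

In \S\ref{S:curves} we set up the curves and find the radius $R$ on the stable model. In \S\ref{S:ladic} we compute $W_k$ from the special fiber, and in \S\ref{S:padic} we compare it with rigid cohomology. The congruences are proved in \S\ref{S:asd} and the two criteria in \S\ref{S:good}. The example in \S\ref{S:ex} shows that the rescaling does not make the congruences trivial.

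\section{The group and its modular curves}\label{S:curves}

\subsection{}
Fix a prime $p$ and embeddings of $\overline\Q$ in $\mathbb C$ and in $\overline\Q_p$. We write $|\cdot|$ for the $p$-adic absolute value. All modular forms have algebraic coefficients. Let $k\ge3$ and $m=k-2$. Let $\mu$ be the least positive integer with $\left(\begin{smallmatrix}1&\mu\\0&1\end{smallmatrix}\right)\in\G$, and put $t=q^{1/\mu}$. We define $R$ to be the largest $r\le1$ such that the $t$-expansions of all modular forms for $\G$, of all weights, converge for $|t|<r$.

Let $\fM$ be the moduli stack of elliptic curves. The group $\G$ defines a finite \'etale covering $\fM_\G\to\fM$ over $\overline\Q$. Taking $t$-expansions means evaluating at a certain $\overline\Q((t))$-point of $\fM_\G$ above the Tate curve. We fix a finite extension $K$ of $\Q_p$, and a model of the covering over $K$ for which this point is defined over $K((t))$. Let $\F_Q$ be the residue field of $K$, and $G_K=\mathrm{Gal}(\overline K/K)$. The space $S_k(\G)\otimes\overline K$ is spanned by forms defined over $K$, and these have coefficients in $K$.

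For a prime $\ell\ne p$, let $V$ be the $m$th symmetric power of the first $\ell$-adic cohomology of the universal elliptic curve. Scholl's representation $W_k$ of $G_K$ is the image of $H^1_c(\fM_{\G,\overline K},V)$ in $H^1(\fM_{\G,\overline K},V)$. Its dimension is $2d$, and Poincar\'e duality gives $W_k\cong W_k^\vee(1-k)$.

\subsection{}\label{SS:level}
Choose $M\ge3$ prime to $p$ and put $G=\mathrm{GL}_2(\Z/M)$. Let $\cX$ be the compactified moduli scheme over $\cO_K$ of elliptic curves with full level $M$ structure \cite{KM}. It is smooth and projective, and each geometric component has at least four cusps. Let $X$ be its generic fiber. A superscript $\circ$ will denote the complement of the cusps. Put $Y^\circ=\fM_\G\times_\fM X^\circ$ and let $\iota:Y^\circ\to Y$ be the smooth compactification. The group $G$ acts on $Y$ and on the universal curve, and
\[
W_k=H^1(Y_{\overline K},\iota_*V)^G .
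\]
A level structure on the Tate curve determines a cusp $y_\infty$ of $Y$. It has the formal parameter $t'=q^{1/\mu'}$, where $\mu'=\mathrm{lcm}(\mu,M)$.

Near a cusp of $\cX$, the universal curve is the Tate curve, by an isomorphism that is unique up to sign. Its $\ell$-adic $H^1$ is the extension of $\Q_\ell(-1)$ by $\Q_\ell$ given by the Kummer class of $q$. Its de Rham $H^1$ has a basis $\omega,\eta$ over $\Z[1/M]((q))$, where $\omega$ is the canonical differential and
\[
\nabla\omega=\eta\otimes dq/q,\qquad\nabla\eta=0
\]
(\cite[Appendix 1]{Ka73}). Let $\cV$ be the $m$th symmetric power of the de Rham $H^1$ on $Y^\circ$. A cuspform $f$ gives a $G$-invariant section $\omega_f=f\,\omega^m\,dq/q$ of $\cV\otimes\Omega^1$.

\subsection{}
We use Berkovich curves over $\mathbb C_p$. A semistable model of a curve is determined by its \emph{vertices}, the points that reduce to generic points of the special fiber. Their complement is the disjoint union of the residue discs of the smooth points and the annuli of the nodes. We need two facts.

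A finite map of curves extends to given semistable models if and only if every point above a vertex is a vertex \cite[Theorem 5.13]{ABBR}. For a hyperbolic marked curve, the skeleton of the stable model is the set of points having no neighborhood that is a closed disc free of marked points. The vertices of that model are the points of the skeleton of positive genus or of valency at least three \cite[Theorem 4.22]{BPR}.

\begin{lemma}\label{lem:stable}
Let $Y'$ be a finite covering of a component of $X_{\overline K}$, \'etale away from the cusps. Let $\cY'$ be the stable model of $Y'$ marked by its cusps.

1. The covering extends to a morphism $\cY'\to\cX$.

2. An open disc in $Y'^{\an}$ that contains exactly one cusp lies in the residue disc of that cusp.
\end{lemma}

\begin{proof}
1. Let $y$ lie above the vertex of $\cX$. The residue discs of the cusps of $X$ give at least four directions at that vertex, and each lifts to a direction at $y$. The lifted direction points into a connected component of the preimage of the disc. That component maps onto the disc, so it contains a cusp, and it does not contain $y$. At a point $y$ which is not a vertex, all but at most two directions point into components of $Y'^{\an}\setminus\{y\}$ that contain no cusp. Hence $y$ is a vertex.

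2. The points of the disc have genus zero. The skeleton meets the disc only along the segment from the cusp to the boundary. So the disc contains no vertex, and it is connected.
\end{proof}

\subsection{}
We can now locate $R$ on the stable model.

\begin{prop}\label{prop:radius}
1. $R\in|\overline K^\times|$. The number $R^\mu$ does not change when $\G$ is intersected with a congruence subgroup.

2. There is an open disc $D\subset Y^{\an}$ around $y_\infty$ on which $t'$ is a coordinate and which is given by $|t|<R$. It lies in the residue disc $D'$ of $y_\infty$ on the stable model.

3. The expansion of every modular form for $\G$ is bounded on $D$. In particular, $R=1$ if and only if all these forms have $p$-adically bounded coefficients.
\end{prop}

\begin{proof}
Let $N$ be a multiple of $M$, and let $Y'$ be the modular curve of $\G\cap\G(N)$. Expansion at $\infty$ is a map to $Y'$ from a formal disc whose coordinate is a root of $q$. We claim that it extends analytically to $|q|<r$, where $r\le1$, if and only if $r\le R^\mu$.

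If it extends, we can pull back any form for $\G$, so $r\le R^\mu$. Conversely, by Galois theory in the fraction field of a ring of modular forms, every function on $Y'$ is a rational expression in forms for $\G$ and forms for $\G(N)$. The latter converge for $|q|<1$. So every function on $Y'$ has a meromorphic expansion on $|q|<R^\mu$, and the map extends because $Y'$ is projective. This proves the claim, and with it the second assertion of 1.

The extended map $s$ is \'etale. Suppose $s(x)=s(x')$ with $x\ne0$. Then $x'=\zeta x$ for a root of unity $\zeta$, and the maps $z\mapsto s(z)$ and $z\mapsto s(\zeta z)$ have the same composite to $X$. They are lifts through an \'etale covering that agree at one point of the punctured disc, so they are equal. Therefore $\zeta=1$, and $s$ is an open immersion. By Lemma \ref{lem:stable}, its image lies in the residue disc of $\infty$. The case $N=M$ gives 2.

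Now take $N$ divisible by $\mu$ as well. By Tate's uniformization, $q^{1/N}$ is a coordinate on the component of $\{|j|>1\}$ around $\infty$ in $X(N)^{\an}$. By Lemma \ref{lem:stable}, it pulls back to a bounded function on the residue disc of $\infty$ in $Y'$. This function has a single simple zero, so it maps that disc isomorphically onto a disc whose radius $r_0$ lies in $|\overline K^\times|$. The claim gives $R^\mu\ge r_0^N$, and the preceding paragraph gives $R^\mu\le r_0^N$. This proves 1.

Finally, a modular form becomes a regular section on the stable model after multiplication by a power of $p$, and $\omega$ generates the Hodge bundle near the reduction of $y_\infty$. This gives 3.
\end{proof}

\section{$\ell$-adic representations}\label{S:ladic}

\subsection{}\label{SS:model}
Add to the vertices of the stable model of $Y$ the midpoint of each of its annuli, and let $\cY$ be the resulting model. Its components are smooth, and it has the same residue discs at the cusps. At each node, one branch is old and the other is new. This orders the branches in a way that is preserved by $G$ and $G_K$.

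Fix a geometric Frobenius element $\sigma\in G_K$. Let $L'/K$ be a finite Galois extension over which $\cY$ is defined, together with its components, nodes and cusps. After adjoining an unramified extension of $K$, we may assume that the order of $\sigma$ on $L'$ is the residue degree of $L'/K$. The fixed field $L$ of $\sigma$ in $L'$ then has residue field $\F_Q$, and $L'/L$ is unramified. So $\cY$ descends to $\cO_L$, with its action of $G$ and its map to $\cX$.

We may take $L'$ as large as we like. In particular, by Proposition \ref{prop:radius} there is an element $\rho$ such that
\begin{equation}\label{eq:rho}
\sigma(\rho)=\rho,\qquad|\rho|=R,\qquad\text{and $\rho=1$ if $R=1$.}
\end{equation}
We fix any such $\rho$, and assume that $L'$ contains an element $\rho'$ with $\rho'^{\,\mu'/\mu}=\rho$.

Let $S$ be the special fiber of $\cY$ with its nodes and cusps removed. It is a smooth affine curve over $\F_Q$. Call a component \emph{cuspidal} if it is contracted to a cusp of $\cX$. The other components of $S$ map to $\cX^\circ$. Indeed, at a smooth point of such a component above a cusp, the function $1/j$ has a horizontal zero, so that point is the reduction of a cusp.

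\subsection{}\label{SS:local}
Let $x$ be a node or a cusp of the geometric special fiber. Let $A_x$ be the annulus of the node, or the punctured residue disc of the cusp. Write $H^i_x$ for the cohomology of $A_x$ with coefficients in $V$.

If $x$ maps to a point of $\cX^\circ$, with elliptic curve $E_x$, then $V$ is constant on $A_x$. Otherwise $q=c\,z^e(1+h)$ on $A_x$, where $z$ is a coordinate, $c$ is a constant and $|h|<1$. The monodromy of $V$ around $A_x$ is then trivial if $e=0$, and is a single unipotent Jordan block if $e\ne0$. We obtain Table \ref{T:local}. There $\chi$ is the line spanned by the character group of the torus of the Tate curve. Every cusp belongs to the last row.

\begin{table}[h]
\begin{tabular}{|c|c|c|}
\hline
$x$ lies above&$H^0_x$&$H^1_x$\\
\hline
a point of $\cX^\circ$&$\Sym^mH^1(E_x)$&$H^0_x(-1)$\\
\hline
a cusp, $e=0$&extension of the $\chi^m(-i)$, $0\le i\le m$&$H^0_x(-1)$\\
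\hline
a cusp, $e\ne0$&$\chi^m$&$\chi^m(-m-1)$\\
\hline
\end{tabular}
\caption{Local cohomology.}\label{T:local}
\end{table}

Consider the nearby cycles of $\iota_*V$ on $\cY$ (\cite[XIII, XV]{SGA7}). On $S$ they form a lisse sheaf $V_s$ in degree zero. This is an extension of the sheaves $\chi^m(-i)$, $0\le i\le m$, on a cuspidal component, and is pulled back from $\cX^\circ$ on the others. At a node, the stalks are $H^0_x$ and $H^1_x$. At a cusp, only $H^0_x$ occurs, because $H^1_x$ maps isomorphically to the stalk of $R^1\iota_*V$.

Since $m\ge1$, the sheaf $\iota_*V$ has no cohomology in degrees $0$ and $2$. Write $\chi_c$ for the Euler characteristic with compact support. In the Grothendieck group of representations of $G\times\sigma^\Z$, we conclude that
\begin{equation}\label{eq:euler}
[H^1(Y_{\overline K},\iota_*V)]=-\chi_c(S,V_s)-\sum_{\text{cusps}}[H^0_x]-\sum_{\text{nodes}}\bigl([H^0_x]-[H^1_x]\bigr).
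\end{equation}

\section{Rigid cohomology}\label{S:padic}

\subsection{}
Choose a branch $\log:L^\times\to L$ of the $p$-adic logarithm with $\log\rho=0$. This is possible by \eqref{eq:rho}. We make $\cV$ into an overconvergent $F$-isocrystal on $S$ over $L$, relative to the $Q$-power Frobenius.

On a component that is not cuspidal, we pull back the $F$-isocrystal of the universal curve from $\cX^\circ$. Near a cusp, its Frobenius for a lifting $\varphi$ is
\begin{equation}\label{eq:frob}
\Phi(\eta)=\eta,\qquad\Phi(\omega)=Q\,\omega+\log\bigl(\varphi(q)/q^Q\bigr)\,\eta .
\end{equation}
For $\varphi(q)=q^Q$ this is the effect of dividing the Tate curve by $\mu_Q$ (\cite[Appendix 2]{Ka73}). The general case follows from Taylor's formula.

On a cuspidal component, we take \eqref{eq:frob} as the definition. There $q$ is a constant times a unit, so $\varphi(q)/q^Q$ is a constant times a function congruent to $1$. Its logarithm is therefore an overconvergent function. The map $\Phi$ is horizontal and compatible with changes of $\varphi$, because locally it multiplies the horizontal section $\omega-\log(q)\eta$ by $Q$. It commutes with $G$, which fixes $q$ and changes $(\omega,\eta)$ by a common sign.

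We also write $\Phi$ for the resulting linear automorphisms of the rigid cohomology groups $H^i(S,\cV)$ and $H^i_c(S,\cV)$. For the rest of this section we extend scalars linearly to $L'$.

\subsection{}
Now let $H^i_x$ denote the de Rham cohomology of $\cV$ on $A_x$. The connection is unipotent on $A_x$. So $H^i_x$ maps isomorphically to the cohomology $H^i_b$ of $\cV$ over the Robba ring of each branch $b$ of the special fiber at $x$.

These spaces are again given by Table \ref{T:local}, with crystalline cohomology in the first row. In the second row, $H^0_x$ has the basis $\eta^{m-i}(\omega-\log(q)\eta)^i$, and $H^1_x=H^0_x\,dz/z$. In the third row, the generators are $\eta^m$ and $\omega^m\,dz/z$. By \eqref{eq:frob}, Frobenius acts as the Tate twists in the table indicate. In particular, the two branches of a node induce the same Frobenius on $H^i_x$.

Crew \cite[9.5]{Crew} proved that, for an overconvergent isocrystal on a smooth affine curve whose local cohomology groups have finite dimension, there is an exact sequence of finite-dimensional spaces
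\begin{equation}\label{eq:crew}
0\to H^0\to\bigoplus_bH^0_b\to H^1_c\to H^1\to\bigoplus_bH^1_b\to H^2_c\to0 .
\end{equation}
It is dual to the same sequence for the dual isocrystal. We apply this to $\cV$ on $S$, which is self-dual up to a twist. Define
\[
\delta^0:H^0(S,\cV)\to\bigoplus_{\text{nodes}}H^0_x,\qquad
\delta^1:H^1(S,\cV)\to\bigoplus_{\text{nodes, cusps}}H^1_x
\]
by restriction at a cusp, and by the difference of the two restrictions at a node. Put $I=\ker\delta^1$ and $J=\operatorname{coker}\delta^0$. Both carry commuting actions of $G$ and $\Phi$.

\begin{lemma}\label{lem:delta}
The map $\delta^0$ is injective and $\delta^1$ is surjective.
\end{lemma}

\begin{proof}
By \eqref{eq:crew} and duality, the cokernel of $\delta^1$ is dual to the kernel of $\delta^0$. Let $Z$ be a component of $S$ that is not contracted in $\cX$. For sufficiently divisible $n$, the eigenvalues of $\Phi^n$ on $H^0(Z,\cV)$ have complex absolute value $Q^{nm/2}$, as we see by evaluating at a point of $Z$. They also equal $1$, as we see by restricting to a branch of $Z$ above a cusp, where $e\ne0$. Since $m\ge1$, it follows that $H^0(Z,\cV)=0$.

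An element of $\ker\delta^0$ that vanishes on one component vanishes on the adjacent ones. Every connected component of the special fiber contains such a $Z$. Hence $\ker\delta^0=0$.
\end{proof}

\begin{theorem}\label{thm:compare}
The polynomial $P(T)=\det(1-T\sigma\mid W_k)$ lies in $\Z[T]$ and is independent of $\ell$. The operator $P(Q^{1-k}\Phi)$ is zero on $I^G$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:delta},
\[
[I]+[J]=[H^1(S,\cV)]-[H^0(S,\cV)]-\sum_{\text{cusps}}[H^1_x]+\sum_{\text{nodes}}\bigl([H^0_x]-[H^1_x]\bigr).
\]
A cusp has one branch and a node has two, so \eqref{eq:crew} turns this into
\begin{equation}\label{eq:euler2}
[I]+[J]=-\chi_c(S,\cV)-\sum_{\text{cusps}}[H^0_x]-\sum_{\text{nodes}}\bigl([H^0_x]-[H^1_x]\bigr).
\end{equation}
Let $g\in G$ and $n\ge1$. We compare the trace of $g\sigma^n$ on \eqref{eq:euler} with that of $g\Phi^n$ on \eqref{eq:euler2}. Let $F$ be the Frobenius endomorphism of the special fiber. Then $gF^n$ is the Frobenius of a twisted form of $S$ over $\F_{Q^n}$, to which the coefficients descend. By the trace formula, the trace on $\chi_c$ is the sum of the traces on the fibers at the fixed points of $gF^n$. This is Grothendieck's theorem for $V_s$, and it is proved for overconvergent $F$-isocrystals in \cite{ELS}.

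Consider a fixed point $x$, which may also be a node or a cusp. If $x$ lies above $\cX^\circ$, then $gF^n$ induces an endomorphism of $E_x$. Its trace on $\Sym^mH^1(E_x)$ is the same integer in both theories. If $x$ lies above a cusp, the trace on $\chi^m(-i)$ is $\pm Q^{ni}$, with the same sign in both theories. So the two traces are equal integers.

Averaging over $G$, we get
\[
P(T)=\det(1-T\Phi\mid I^G)\det(1-T\Phi\mid J^G).
\]
The power sums of the eigenvalues $\alpha$ of $\sigma$ on $W_k$ lie in $|G|^{-1}\Z$, so $P\in\Z[T]$. By the Cayley--Hamilton theorem, $\prod(\Phi-\alpha)$ is zero on $I^G$. By Poincar\'e duality, the $\alpha$ are permuted by $\alpha\mapsto Q^{k-1}/\alpha$. Hence this product is a nonzero multiple of $P(Q^{1-k}\Phi)$.
\end{proof}

For independence of $\ell$ of such traces in general, compare \cite{Och}.

\section{Atkin--Swinnerton-Dyer congruences}\label{S:asd}

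\subsection{}
Congruences are taken in $\overline\Q_p$, so that $x\equiv0\bmod y$ means $|x|\le|y|$. A coefficient whose index is not an integer is zero.

\begin{theorem}\label{thm:asd}
Let $\G\subset\SL$ have finite index, let $k\ge3$, and let $p$ be any prime. Let $\sigma\in G_K$ be a geometric Frobenius element, write $\det(1-T\sigma\mid W_k)=\sum_{i=0}^{2d}A_iT^i$, and let $\rho$ satisfy \eqref{eq:rho}. For $f=\sum a(n)t^n\in S_k(\G)$, put $b(n)=a(n)\rho^n$. Then there is an integer $c$ such that
\begin{equation}\label{eq:asd}
\sum_{i=0}^{2d}A_i\,b(n/Q^i)\equiv0\mod p^{-c}n^{k-1}\qquad\text{for all }n\ge1 .
\end{equation}
\end{theorem}

\begin{proof}
By linearity, we may assume that $f$ is defined over $K$. Put $u=t/\rho$ and $w=t'/\rho'$. Then $f=\sum b(n)u^n\in L[[u]]$, and the disc $D$ of Proposition \ref{prop:radius} is $\{|w|<1\}$. Let $\theta=q\,d/dq$, so that $\theta u^n=(n/\mu)u^n$.

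Suppose first that $D\ne D'$. The operator $\theta^{-1}:h\mapsto\int h\,dq/q$ preserves the space of analytic functions on $D'$ that vanish at $y_\infty$. So $\theta^{1-k}f$ is analytic on $D'$, and it is bounded on the strictly smaller disc $D$. Thus $b(n)/n^{k-1}$ is bounded, and \eqref{eq:asd} holds term by term.

Suppose now that $D=D'$. The form $\omega_f$ is defined on all of $Y^\circ$, so its two restrictions at a node agree. It has no constant term at any cusp, and it is invariant under $G$. Its class therefore lies in $I^G$, and Theorem \ref{thm:compare} gives
\begin{equation}\label{eq:killed}
P(Q^{1-k}\Phi)[\omega_f]=0\quad\text{in }H^1(S,\cV).
\end{equation}

The completed local ring of $\cY\otimes\cO_{L'}$ at the reduction of $y_\infty$ is $\cO_{L'}[[w]]$. Let $\cE$ be the field of series $\sum_{n\in\Z}c_nw^n$ whose coefficients $c_n\in L'$ are bounded and tend to $0$ as $n\to-\infty$. Expansion in $w$ gives a map, compatible with $\Phi$, from $H^1(S,\cV)$ to the de Rham cohomology of $\cV\otimes\cE$. The monomials $\omega^{m-i}\eta^i$ form a basis of $\cV\otimes\cE$.

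The action of $\Phi$ on this cohomology does not depend on the lifting of Frobenius to $\cE$. Indeed, let $\varphi,\varphi'$ be two liftings and put $\epsilon=\varphi'(w)-\varphi(w)$, so that $|\epsilon|<1$. Taylor's formula gives the homotopy
\[
v\,dw\longmapsto\sum_{i\ge0}\frac{\epsilon^{i+1}}{(i+1)!}\,\Phi\bigl(\nabla_{d/dw}^{\,i}v\bigr).
\]
To see that it converges, note that $\nabla_{d/dw}^{\,i}/i!=w^{-i}\binom{w\,d/dw+B}{i}$, where $B$ is a constant matrix with $B^{m+1}=0$. This operator has norm $O(i^m)$.

We choose the lifting with $\varphi(w)=w^Q$; it acts on $L'$ by the Frobenius of $L'/L$. Since $q=\rho^\mu w^{\mu'}$ and $\rho\in L$, we have $\varphi(q)/q^Q=\rho^{\mu(1-Q)}$. The logarithm of this number is zero. So \eqref{eq:frob} gives, for bounded $h\in L[[u]]$,
\[
Q^{1-k}\Phi\bigl(h(u)\,\omega^m\,dq/q\bigr)=h(u^Q)\,\omega^m\,dq/q .
\]
Put $h=\sum_iA_i\sum_nb(n)u^{nQ^i}$. By \eqref{eq:killed}, there are $\xi_i\in\cE$ with
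\[
h\,\omega^m\,dq/q=\nabla\Bigl(\sum_{i=0}^m\xi_i\,\omega^{m-i}\eta^i\Bigr).
\]
This says that $\theta\xi_0=h$, and that $\theta\xi_i=-(m-i+1)\xi_{i-1}$ for $1\le i\le m$. Hence $h=(-1)^m\theta^{k-1}\xi_m/m!$. The coefficients of $\xi_m$ are bounded, and comparing the coefficients of $u^n$ gives \eqref{eq:asd}.
\end{proof}

\begin{cor}\label{cor:three}
Suppose that $\dim S_k(\G)=1$ and $Q=p$. Let $A\in\Z$ and $B=\pm p^{k-1}$ be the trace and determinant of $\sigma$ on $W_k$. Then, for some $c$,
\[
b(np)-A\,b(n)+B\,b(n/p)\equiv0\mod p^{-c}(np)^{k-1}\qquad\text{for all }n\ge1 .
\]
\end{cor}

\subsection{}
The rescaling cannot be omitted. If \eqref{eq:asd} holds with $a(n)$ in place of $b(n)$, then induction on $n$ gives $|a(n)|\le|p|^{-c}$, since $A_0=1$ and $A_i\in\Z$. So it can hold in that form only if $f$ has bounded denominators at $p$. Conversely, if $R=1$, then no rescaling occurs in Theorem \ref{thm:asd}, however bad the reduction may be.

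\section{Good reduction and denominators}\label{S:good}

\subsection{}
In this section $-1\in\G$ and $k$ is even, and we enlarge $K$ whenever it is convenient. The \emph{level} of $\G$ is the least common multiple of its cusp widths. We say that $\G$ has \emph{potentially good reduction} if, for $K$ large enough, $\fM_\G\to\fM$ extends to a finite \'etale covering of $\fM$ over $\cO_K$. We say that $\G$ has \emph{bounded denominators} if every modular form for $\G$ has $p$-adically bounded coefficients at every cusp. Let $\cN$ be the monodromy operator on $W_k$. It is zero if and only if inertia has finite image.

\begin{prop}\label{prop:short}
If $\G$ has bounded denominators, then $\cN^2=0$ on every $W_k$.
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:radius} to the conjugates of $\G$. Each cusp of $Y$ then lies in a disc that maps onto the residue disc of a cusp of $X$, with degree equal to the ramification index. By counting degrees, these discs fill up the locus $|j|>1$. So $\cY$ has no cuspidal component and no node above a cusp. By \S\ref{SS:local}, the inertia group of $L$ acts trivially on the sheaves of nearby cycles. These occur in degrees $0$ and $1$ only, so $\cN^2=0$.
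\end{proof}

\subsection{}
Let $X_\G$ be the compact modular curve of $\G$. As $m$ is even, $V$ descends to the part of $X_\G$ where $j\ne0,1728,\infty$, and $W_k$ is the first cohomology of its direct image on $X_\G$. Where $|j|>1$, the sheaf $V$ is the $m$th symmetric power of the Kummer extension of $q$.

Consider the semistable models of $X_\G$, with smooth components, in which the cusps reduce to distinct smooth points and $j$ extends to a morphism to $\mathbb P^1$. Call a component $Z$ \emph{horizontal} if $j$ is not constant on it, and \emph{cuspidal} if it is contracted to $j=\infty$. In both cases, let $q_Z$ be the reduction to $Z$ of $1/j$, scaled by a constant so that it is a unit at the generic point. We will use the following condition.
\begin{itemize}
\item[$(*)$] For every cuspidal component $Z$ of every such model, the divisor of $q_Z$ is supported on at most two points.
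\end{itemize}

\begin{prop}\label{prop:long}
If $(*)$ fails, then $\cN^{k-3}\ne0$ on $W_k$ for every even $k\ge4$.
\end{prop}

\begin{proof}
Let $Z$ be a cuspidal component on which the divisor of $q_Z$ has at least three points. Let $Z^\circ$ be the complement of the nodes and cusps in $Z$, and $Z^*\supset Z^\circ$ the complement of that divisor. Put $\Lambda=\Q_\ell[\nu]/(\nu^{m+1})$, and choose a generator of $\Z_\ell(1)$.

Along $Z^\circ$, the function $q$ is a unit times a constant of valuation $a>0$. So the nearby cycles of $V$ on $Z^\circ$ form a local system $\cL$ of free $\Lambda$-modules of rank one, with monodromy $\exp(\kappa\nu)$, where $\kappa$ is the Kummer character of $q_Z$. The monodromy operator of $K$ acts on $\cL$ as $a\nu$. The natural map $H^1_c(Z^\circ,\cL)\to H^1(Z^\circ,\cL)$ factors through $W_k$. Its image $C$ is therefore a subquotient of $W_k$ on which $\cN=a\nu$.

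The space $C$ is the first cohomology of the direct image of $\cL$ on $Z$, and $\cL$ extends to a local system on $Z^*$. So $C$ is the kernel of the restriction of $H^1(Z^*,\cL)$ to the punctured neighborhoods of the points of $Z\setminus Z^*$. Each of these local groups is $\Lambda/\nu$. It follows that $C\supset\nu H^1(Z^*,\cL)$.

The pro-$\ell$ fundamental group of $Z^*$ is free, on generators $\gamma_1,\dots,\gamma_r$ with $r\ge2$. Thus $H^1(Z^*,\cL)$ is the quotient of $\Lambda^r$ by the vector $(\exp(\kappa(\gamma_i)\nu)-1)_i$. Since $\kappa\ne0$, this quotient is isomorphic to $\Lambda^{r-1}\oplus\Lambda/\nu$. Hence $\nu^{m-1}C\ne0$.
\end{proof}

\begin{lemma}\label{lem:chain}
Assume $(*)$. If $Z$ is horizontal or cuspidal, then the order of every zero of $q_Z$ is the width of some cusp.
\end{lemma}

\begin{proof}
A zero at a smooth point of the special fiber is the reduction of a cusp, and its order is the width. Suppose that $q_Z$ has a zero of order $e$ at a node, and let $Z'$ be the other component there. Then $q_{Z'}$ has a pole of order $e$, and $1/j$ has larger valuation along $Z'$ than along $Z$. So $Z'$ is cuspidal, and by $(*)$ the function $q_{Z'}$ has a single zero, of order $e$. We repeat the argument. The valuations increase, so the process ends at a cusp.
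\end{proof}

\subsection{}
In the next theorem, the implications from 1 to 2 and from 1 to 3 are well known (cf.\ \cite{Sch85}). The point is that a single weight detects bad reduction.

\begin{theorem}\label{thm:nos}
Suppose that $-1\in\G$ and that $p$ does not divide the level of $\G$. The following are equivalent.
\begin{itemize}
\item[1.] $\G$ has potentially good reduction.
\item[2.] $\G$ has bounded denominators.
\item[3.] Inertia has finite image on $W_k$ for every even $k\ge4$.
\item[4.] $\cN^{k-3}=0$ on $W_k$ for some even $k\ge4$.
\end{itemize}
\end{theorem}

\begin{proof}
In \S\ref{SS:level}, take $M$ divisible by the level. Then $Y\to X$ is \'etale, also at the cusps. Let $\cY_0$ be the normalization of $\cX$ in $Y$. By the Zariski--Nagata purity theorem, $\cY_0\to\cX$ is \'etale as soon as it is \'etale above the generic points of the special fiber. Since $\fM=[\cX^\circ/G]$ over $\cO_K$, condition 1 says exactly that $\cY_0\to\cX$ is \'etale for $K$ large.

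Assume 1. The residue discs of the cusps of $\cY_0$ map isomorphically to those of $\cX$, which gives 2. Also, $\cY_0$ is smooth and has no cuspidal component. So the nearby cycles lie in degree zero and inertia acts trivially on them, which gives 3. Clearly 3 implies 4. By Proposition \ref{prop:short}, 2 implies 4 with $k=6$.

Assume 4. By Proposition \ref{prop:long}, condition $(*)$ holds. By Lemma \ref{lem:chain}, the function $j$ has a pole of order prime to $p$ on each horizontal component. So each horizontal component is separable over the $j$-line. The special fiber is reduced, and hence the Gauss valuation of $K(j)$ is unramified in $K(X_\G)$. Because $-1\in\G$, the function field of each component of $Y$ is a compositum of $K(X_\G)$ with that of a component of $X$. Therefore $\cY_0\to\cX$ is \'etale above the generic points of the special fiber, and 1 follows.
\end{proof}

\subsection{}
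If $p$ divides the level, even congruence subgroups have bad reduction. The denominators can still be detected.

\begin{theorem}\label{thm:den}
Suppose that $-1\in\G$. Let $p$ be any prime, let $N$ be a multiple of the level, and put $\G_N=\G\cap\pm\G(N)$. If $\G$ has bounded denominators, then $\cN^2=0$ on $W_k(\G_N)$ for all even $k\ge4$. Otherwise $\cN^{k-3}\ne0$ on $W_k(\G_N)$ for all even $k\ge4$. In particular, $\G$ has bounded denominators if and only if $\cN^2=0$ on $W_6(\G_N)$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:radius}, we may replace $\G$ by $\G_N$, all of whose cusps have width $N$. The first assertion is Proposition \ref{prop:short}. By Proposition \ref{prop:long}, it remains to show that $(*)$ implies bounded denominators.

Let $\lambda\in K$ with $0<|\lambda|<1$. Around a cusp of $X(N)$, put $w=q^{1/N}/\lambda$ and consider the closed disc $U=\{|w|\le1\}$. The map $X_\G\to X(N)$ is finite \'etale over $U$. Choose a model in which every point above the Gauss point of $U$ is a vertex, and let $Z$ be one of the corresponding components. It is cuspidal, and $q_Z$ is a constant times the $N$th power of the reduction of $w$. By $(*)$ and Lemma \ref{lem:chain}, $q_Z$ has a single zero, of order $N$. So $w$ has degree one on $Z$. In other words, the Gauss point of $U$ splits completely.

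By purity, the normalization of $\cO_K\langle w\rangle$ in the covering is finite \'etale. Its special fiber is a disjoint union of copies of the affine line, so the covering splits over $U$ by Hensel's lemma. Hence the expansions at all cusps converge on $U$. Letting $|\lambda|$ tend to $1$, we find that $R=1$ for every conjugate of $\G$.
\end{proof}

\section{An example}\label{S:ex}

Let $p$ be odd. The function
\[
1+s=\frac{\eta(z)^{16}\eta(4z)^8}{\eta(2z)^{24}}=1-16q+\cdots,
\]
where $\eta$ is now Dedekind's function, is a Hauptmodul for $\G_0(4)$ with its zero and pole at cusps. Let $\G$ be the subgroup of index $p$ that fixes $y=(1+s)^{1/p}$. Here $\mu=1$, we may take $K=\Q_p$, and $\Z_p[[s]]=\Z_p[[q]]$. Every form for $\G$ is a polynomial in $y$ whose coefficients are weakly holomorphic forms for $\G_0(4)$. So $R$ is the radius of convergence of $y$, namely $|p|^{p/(p-1)}$.

Take $f=\Delta\,y\in S_{12}(\G)$. By Theorem \ref{thm:asd}, the numbers $n^{-11}\sum A_ib(n/p^i)$ are bounded. We show that this is due to cancellation: already $b(n)/n^2$ is unbounded.

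For $g\in\Z_p[[s]]$, the series
\[
\tilde g=\sum_{i\ge0}\Bigl(-p(1+s)\frac d{ds}\Bigr)^i\bigl(p(1+s)g\bigr)\in p\Z_p[[s]]
\]
satisfies $d(y\tilde g)=yg\,ds$ and $\tilde g(0)\equiv pg(0)\bmod p^2$. In particular, $\int yg\,ds$ is bounded on $|s|<R$. Now write $\Delta\,dq/q=g\,ds$. Then $g(0)$ is a unit, so
\[
\theta^{-1}f=y\tilde g-\tilde g(0),\qquad\tilde g(0)\ne0 .
\]
We have $dq/q\in ds/s+\Z_p[[s]]\,ds$. Integrating once more, we find that $\theta^{-2}f$ differs by a function bounded on $|s|<R$ from
\[
\tilde g(0)\int(y-1)\frac{ds}s=\tilde g(0)\sum_{n\ge1}\binom{1/p}{n}\frac{s^n}n .
\]
For $n=p^r$, we have $\bigl|\binom{1/p}{n}/n\bigr|R^n=|p|^{1/(p-1)-r}$, which tends to infinity with $r$. So $\theta^{-2}f$ is unbounded on $|q|<R$, as claimed.

\end{document}
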